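\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathbb{I}}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[How to randomize and when to commit]{How to randomize and when to
commit: Minimax policies for two-armed bandits with time effects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study adaptive experiments with two treatments in which the welfare of the
subjects matters and baseline outcomes may change arbitrarily over time. We
solve two minimax regret problems exactly in continuous time: the discounted
two-armed bandit, and the generalized Wald problem with any sampling cost and
any weight on in-sample welfare. In both, the minimax rule is unique and a
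least-favorable prior puts the treatment effect on two points. Whenever
in-sample welfare matters, the rule is adaptive and randomized. In the Wald
problem without monetary costs it is square-root Thompson sampling, stopped
when the posterior probability of one treatment reaches about $0.859$. In the
bandit it is given by one ordinary differential equation and commits to a
treatment in finite time. The same rules attain the sharp asymptotic minimax
regret in discrete time, uniformly over all treatment effects and all
distributions of outcomes in $[0,1]$.
\end{abstract}

\maketitle

\section{Introduction}

An experiment gives some of its subjects the worse treatment. This is the main
reason to let assignment probabilities respond to the data, whether in a
clinical trial or on an online platform. A standard objection is that outcomes
drift. If the assignment probabilities and the baseline both change over time,
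a comparison of sample means confounds the treatment effect with the trend
(see Robertson et al., 2023, for a review). This paper asks which design is
optimal for a decision maker (DM) who takes both concerns seriously.

Adusumilli (2022) solved the design problem under minimax regret when the only
cost of experimenting is a fee per observation. In that generalized Wald
problem, the optimal allocation ignores the data. Once the outcomes of the
subjects enter welfare, the problem becomes a bandit problem. Minimax rules for
the two-armed bandit have been sought since Robbins (1952). When both arms are
unknown, the available results are bounds and numerical approximations.

We give an exact solution when nature chooses both the treatment effect and a
time effect common to the two treatments. We treat two objectives. The first is
the generalized Wald problem with an arbitrary weight on in-sample welfare. The
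second is the two-armed bandit with geometric discounting. To our knowledge,
this is the first exact minimax solution of a bandit problem in which both
means are unrestricted.

The optimal rule tracks one statistic, the running sum of outcomes weighted by
centered assignments. It assigns each treatment with probability inversely
proportional to the square root of that treatment's current opportunity cost,
and it commits when the statistic reaches a fixed threshold. If the only cost
of a trial is the harm to its subjects, the assignment probability is
\[
\frac{\sqrt p}{\sqrt p+\sqrt{1-p}},
\]
where $p$ is the posterior probability, under the least-favorable prior, that
the treatment is the better one. This is the tempered form of Thompson's (1933)
rule that is used as a heuristic in clinical trials (Thall and Wathen, 2007).

The main difficulty is to show that a two-point prior is least favorable. The
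Bayes rule for the bandit has no known closed form. Its regret also does not
vanish as the treatment effect grows, so large effects are serious candidates
for the worst case. We resolve this through an exact factorization of the
regret function and a comparison of occupation measures. The proof of
optimality involves no numerical computation.

\subsection{Related literature}

The closest work is Adusumilli (2022), from which we take the formulation as a
game against nature and the use of two-point priors. That paper's theorem for
equal variances corresponds to our Wald problem with no weight on in-sample
welfare. In that case time effects cost nothing.

For the finite-horizon bandit without time effects, Vogel (1960) and Bather
(1983) bound the minimax regret, and Kolnogorov (2017) computes it numerically.
Adusumilli (2021) characterizes Bayes risk by a partial differential equation,
finds a two-point least-favorable prior numerically for one unknown arm, and
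conjectures discrete support for more arms. If the sum of the two means is
known, the myopic rule is optimal and there is no reason to explore (Feldman,
1962; Kobzar and Kohn, 2022).

Bandits with an adversarial baseline are known as action-centered or
semiparametric bandits (Greenewald et al., 2017; Krishnamurthy, Wu and
Syrgkanis, 2018). The centered statistic comes from this literature, which
builds on Robinson (1988). Krishnamurthy et al.\ show that randomization is
necessary and obtain the optimal rate of regret up to logarithms. For two arms
with discounting, we obtain the exact constant and the optimal policy.

Qin and Russo (2024) combine in-sample and post-experiment costs, as we do.
They allow many arms, but hold the treatment effects fixed as the population
grows. Robbins and Siegmund (1974) study location-invariant sequential tests
under adaptive allocation. Sampling in inverse proportion to the square root of
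a known cost is classical (Cochran, 1977). Our Bayesian problem is a control
problem of the type studied by Bolton and Harris (1999) and Moscarini and Smith
(2001).

\section{Setup under incremental learning}\label{sec:setup}

There are two treatments $a\in\{0,1\}$. Their mean rewards at time $t$ are
\[
\mu_1(t)=\nu_t+\theta/2,\qquad \mu_0(t)=\nu_t-\theta/2,
\]
where the treatment effect $\theta\in\mathbb R$ and the time effect $\nu$ are
unknown. The treatments have a common variance, normalized to $1$. The DM
assigns treatment $1$ with probability $\pi_t$ and observes
\[
dX_1=\mu_1(t)\pi_t\,dt+\sqrt{\pi_t}\,dB_1,\qquad
dX_0=\mu_0(t)(1-\pi_t)\,dt+\sqrt{1-\pi_t}\,dB_0,
\]
where $B_1,B_0$ are independent Wiener processes. Throughout, we write
\[
u=2\pi-1,\qquad v=\pi(1-\pi)=(1-u^2)/4 .
\]
The signals are equivalent to $X=X_1+X_0$ and the centered statistic
\[
Z_t=\int_0^t\{(1-\pi_s)\,dX_1-\pi_s\,dX_0\}.
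\]
For independent Wiener processes $\tilde B,\tilde B'$, these satisfy
\begin{equation}\label{eq:ZX}
dZ=\theta v\,dt+\sqrt v\,d\tilde B,\qquad
dX=(\nu+\theta u/2)\,dt+d\tilde B' .
\end{equation}
We allow every progressively measurable $\pi$, and every progressively
measurable $\nu$ that is bounded on bounded time intervals.\footnote{We use the
weak formulation. The filtration is generated by canonical processes $(B,X)$
and an independent randomization device, and $Z=\int\sqrt v\,dB$. The law under
$(\theta,\nu)$ is obtained from Wiener measure by Girsanov's theorem, giving
$B$ the drift $\theta\sqrt v$ and $X$ the drift $\nu+\theta u/2$.} Thus the time
effect may react to the experiment. Theorem \ref{thm:main} shows that this
ability does not raise the minimax regret.

\subsection{The two problems}

Let $\theta^+=\max\{\theta,0\}$. In the \emph{Wald problem}, a decision rule
$\bm d=(\pi,\tau,\delta)$ also specifies a stopping time $\tau$ and a treatment
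$\delta\in\{0,1\}$ to be implemented on the population. Its regret is
\[
V(\bm d,\theta,\nu)=\E\left[\theta^+-\theta\delta
+\int_0^\tau\{c+\lambda(\theta^+-\theta\pi_t)\}\,dt\right].
\]
Here $c\ge0$ is the sampling cost, $\lambda\ge0$ is the weight on the subjects,
and $c+\lambda>0$. Regret is taken to be infinite unless $\tau<\infty$ almost
surely.

In the \emph{bandit problem}, a decision rule consists of $\pi$ alone. Measuring
time so that the discount rate is $1$, its regret is
\[
V(\bm d,\theta,\nu)=\E\int_0^\infty e^{-t}(\theta^+-\theta\pi_t)\,dt .
\]
In both problems the DM minimizes
$V_{\max}(\bm d)=\sup_{\theta,\nu}V(\bm d,\theta,\nu)$.

\subsection{Bayesian formulation}\label{sec:bayes}

For $\Delta>0$, let $P_\Delta$ be the following strategy of nature: draw
$\theta=\pm\Delta$ with equal probabilities and set $\nu_t=-\theta u_t/2$. By
(\ref{eq:ZX}), $X$ is then pure noise. The posterior probability that
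$\theta>0$ is $p_t=(1+m_t)/2$, where $m_t=\tanh(\Delta Z_t)$.

It is convenient to use \emph{normalized units}: put $x=\theta/\Delta$ and
$z=\Delta Z$, multiply time by $\Delta^2$, and multiply regret by $\Delta$.
Then $dz=xv\,dt+\sqrt v\,d\tilde B$, and both objectives take the form
\[
\E\left[\int_0^\tau e^{-\rho t}\{\bar c+\lambda(x^+-x\pi_t)\}\,dt
+Ne^{-\rho\tau}(x^+-x\delta)\right],\qquad N=\Delta^2 .
\]
In the Wald problem, $\rho=0$ and $\bar c=c/\Delta$. In the bandit problem,
$\rho=1/N$, $\bar c=0$ and $\lambda=1$. Stopping then means setting
$\pi=\delta$ forever, and $\tau=\infty$ is allowed.

The minimal Bayes regret $W=W_\Delta$, as a function of $m$, is the even $C^1$
function that satisfies, for some $\bar m\in(0,1)$,
\begin{equation}\label{eq:W}
W''(m)=-\frac{2\gamma(m)}{(1-m^2)^2}\ \text{ if }|m|<\bar m,\qquad
W(m)=\frac N2(1-|m|)\ \text{ if }|m|\ge\bar m,
\end{equation}
where
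\begin{equation}\label{eq:gamma}
\gamma=h+\sqrt{h^2-\lambda^2m^2},\qquad h=\lambda+2\bar c-2\rho W .
\end{equation}
This is proved in Lemmas \ref{lem:exist} and \ref{lem:bayes}. The function
$\gamma$ is the shadow price of information. Let $b>0$ solve $\tanh b=\bar m$.
The Bayes rule $\bm d_\Delta$ is
\begin{equation}\label{eq:rule}
\pi_t=\frac12+\frac{\lambda m_t}{2\gamma(m_t)},\qquad
\tau=\inf\{t:|Z_t|\ge b/\Delta\},\qquad \delta=\I\{Z_\tau>0\}.
\end{equation}
We regard $p,\gamma,\pi,u,v$ as functions of either $m$ or $z$, with
$m=\tanh z$.

\section{Minimax regret and optimal decision rules}\label{sec:main}

Let $U(\Delta)=W_\Delta(0)/\Delta$ denote the minimal Bayes regret under
$P_\Delta$ in the original units.

\begin{thm}\label{thm:main}
In each of the two problems, $U$ has a unique maximizer $\Delta^*$. Let
$\bm d^*=\bm d_{\Delta^*}$ and $V^*=U(\Delta^*)$.
\begin{enumerate}
\item[(i)] The regret of $\bm d^*$ does not depend on $\nu$. It equals $V^*$ at
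$\theta=\pm\Delta^*$ and is strictly smaller at every other $\theta$. Hence
$(\bm d^*,P_{\Delta^*})$ is a Nash equilibrium, and
$\inf_{\bm d}V_{\max}(\bm d)=V_{\max}(\bm d^*)=V^*$.
\item[(ii)] Up to null sets, $\bm d^*$ is the only minimax rule.
\item[(iii)] The minimax regret is still $V^*$ if $\nu$ is restricted to be a
non-random continuous function of time.
\end{enumerate}
\end{thm}

In the next two statements, $p$ is the posterior under $P_{\Delta^*}$.

\begin{cor}\label{cor:wald}
In the Wald problem, the minimax sampling rule satisfies
\[
\frac{\pi}{1-\pi}=\sqrt{\frac{c+\lambda\Delta^*p}{c+\lambda\Delta^*(1-p)}} .
\]
If $c=0$, then $b\approx0.903$ is the unique positive root of
\begin{equation}\label{eq:b}
2e^{b}(b\sinh b+2\cosh b-2)=\sinh2b+2b+4\sinh b .
\end{equation}
The experiment stops when $\max\{p,1-p\}=1/(1+e^{-2b})\approx0.859$, and
\[
\Delta^*=\sqrt{\lambda(\sinh2b+2b+4\sinh b)}\approx2.98\sqrt\lambda,\qquad
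V^*=\frac{2\Delta^*}{1+e^{2b}}\approx0.842\sqrt\lambda .
\]
\end{cor}

\begin{cor}\label{cor:bandit}
In the bandit problem, the minimax sampling rule satisfies
\[
\frac{\pi}{1-\pi}=\sqrt{\frac{p-\rho W}{1-p-\rho W}}\qquad\text{for }|z|<b .
\]
It increases continuously from $0$ at $z=-b$ to $1$ at $z=b$, and the DM
commits to one treatment after a time with finite expectation. There is
$z^*\in(0,b)$ such that $\pi\le p$ on $[0,z^*]$ and $\pi\ge p$ on $[z^*,b]$.
\end{cor}

\subsection{Proof sketch of Theorem \ref{thm:main}}

The rule $\bm d_\Delta$ uses the data only through $Z$. Its normalized regret is
therefore an even function $R(x)$ that does not involve $\nu$. A verification
argument shows that $\bm d_\Delta$ is the DM's best response to $P_\Delta$. The
task is to find a $\Delta$ for which $R$ has its global maximum at $x=1$.

For $x\ge0$, the first-order condition for $\pi$ yields the factorization
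$R(x)-R(1)=(x-1)D(x)$, where
\begin{equation}\label{eq:D}
D(x)=\E_x\left[\int_0^\tau e^{-\rho t}\,\frac{1-\pi}{2p}\,(\lambda-\gamma)\,dt
+Ne^{-\rho\tau}\I\{z_\tau=-b\}\right].
\end{equation}
We choose $\Delta$ so that $D(1)=0$. We must then show that $D(x)$ has the sign
of $1-x$.

In the Wald problem the integrand in (\ref{eq:D}) is negative. Raising $x$
lowers the relative weight of the positive terminal term, which gives the
result. In the bandit problem the integrand changes sign. We prove that
$\gamma$ is monotone in $|z|$, so there is one sign change on each side of the
origin. It occurs where $\pi=p$, and this allows a monotone likelihood ratio
argument for $x\le3$. For $x>3$ we add a comparison of hazard rates. This rests
on the bound $u'(z)\ge2\sqrt\rho$ and the inequality $1/\ln2>\sqrt2$.

For part (iii), nature draws $\nu$ as a very volatile Brownian motion. The DM
then learns from $X$ only when she moves $\pi$ away from its recent average.
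We show that such movements gain her nothing in the limit.

\subsection{Discussion}

\subsubsection{Sampling rule}

When $\lambda=0$, (\ref{eq:rule}) gives equal allocation, and the condition
$D(1)=0$ becomes $y(e^y-2)=\sinh y$ with $y=2b\approx1.178$. This agrees with
Adusumilli (2022). When $\lambda>0$, Theorem \ref{thm:main}(ii) shows that no
fixed allocation is minimax. It also excludes Thompson sampling and all
deterministic index rules.

In the Wald problem the minimax rule is always closer to equal allocation than
Thompson sampling is. In the bandit problem it is more cautious than Thompson
sampling when the evidence is weak, and bolder when the evidence is strong.
Since $\gamma=(2p-1)/(2\pi-1)$ there, the condition $D(1)=0$ reads
\[
\E_1\int_0^\infty\rho e^{-\rho t}\,\frac{2p_t-1}{2\pi_t-1}\,dt=1 .
\]
So the least-favorable effect is the one at which the Bayes rule agrees with
Thompson sampling on average.

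\subsubsection{Benefit of adaptive randomization}

A coarse numerical integration of (\ref{eq:W}) for the bandit, which no proof
uses, gives $\Delta^*\approx3.4$, $b\approx1.4$ and $V^*\approx0.62$. For
comparison, a rule that allocates equally until $|Z|=y$ and then commits has
regret $2\{1-\sinh(4y)/\cosh(\sqrt{24}\,y)\}$ at $\theta=4$. The minimum over
$y$ is about $0.67$. The worst-case gain from adaptive randomization, beyond
that from optimal stopping, is therefore positive but moderate.

\section{Bounded outcomes and small cost asymptotics}\label{sec:discrete}

Units $j=1,2,\dots$ now arrive one at a time, $n$ per unit of time. Given the
history $\mathcal F_{j-1}$, nature draws potential outcomes
$(Y_j(1),Y_j(0))\in[0,1]^2$ from any distribution such that
\[
\E[Y_j(1)-Y_j(0)\mid\mathcal F_{j-1}]=\vartheta ,
\]
where $\vartheta\in[-1,1]$ is a constant. Conditionally independently, the DM
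draws $A_j\sim\mathrm{Bernoulli}(\pi_j)$ and observes $Y_j=Y_j(A_j)$. Let
$\mathcal E$ be the set of all such environments, with all values of
$\vartheta$.

Put $\theta=2\sqrt n\,\vartheta$. If $J$ is the number of units sampled, regret
in the Wald problem is
\[
V_n=\E\Big[\theta^+-\theta\delta
+\frac1n\sum_{j\le J}\{c+\lambda(\theta^+-\theta\pi_j)\}\Big].
\]
Regret in the bandit problem is
\[
V_n=\E\Big[\frac1n\sum_{j\ge1}(1-1/n)^{j-1}(\theta^+-\theta\pi_j)\Big].
\]

Define the rule $\bm d_n$ as follows. After observing $Y_j$, draw $\xi_j=1$
with probability $Y_j$, and $\xi_j=-1$ otherwise. Starting from $Z_0=0$, update
\[
Z_j=Z_{j-1}+(A_j-\pi_j)\xi_j/\sqrt n ,
\]
and apply (\ref{eq:rule}) with $\Delta=\Delta^*$ to the current value of $Z$.

\begin{thm}\label{thm:discrete}
In each of the two problems,
\[
\lim_{n\to\infty}\inf_{\bm d}\sup_{P\in\mathcal E}V_n(\bm d,P)
=\lim_{n\to\infty}\sup_{P\in\mathcal E}V_n(\bm d_n,P)=V^* .
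\]
\end{thm}

The supremum is not confined to a local neighborhood, and stopping times need
not be bounded. In unscaled terms, the two-armed semiparametric bandit with
rewards in $[0,1]$ and discount factor $\beta=1-1/n$ has minimax discounted
regret $(V^*/2+o(1))(1-\beta)^{-1/2}$.

\section{Conclusion}

With unrestricted time effects, the discounted two-armed bandit and the Wald
problem with in-sample welfare each have a unique minimax rule. It combines
square-root randomization with a constant stopping threshold. Our analysis is
limited to two treatments, a common variance and stationary objectives. We have
not solved the finite-horizon bandit. Nor have we solved the game in which the
baseline is known to be constant, for which $V^*$ is only an upper bound.

\appendix

\section{Proofs}

We use the normalized units of Section \ref{sec:bayes} unless stated otherwise.
From (\ref{eq:gamma}), $\gamma+\lambda^2m^2/\gamma=2h$. Completing the square
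gives, for all $m,u\in[-1,1]$,
\begin{equation}\label{eq:square}
\ell(m,u)-\frac{1-u^2}{4}\gamma(m)-\rho W(m)
=\frac{\gamma(m)}4\Big(u-\frac{\lambda m}{\gamma(m)}\Big)^2,
\end{equation}
where $\ell(m,u)=\bar c+\lambda(1-mu)/2$ is the posterior flow regret.

\subsection{The DM's response to $P_\Delta$}

\begin{lem}\label{lem:exist}
Equations (\ref{eq:W})--(\ref{eq:gamma}) have an even, concave, $C^1$ solution
$W$. The function $\gamma$ is continuous and positive on $[-1,1]$. For
$|m|<\bar m$, we have $h>\lambda|m|$ and $W<N(1-|m|)/2$.
\end{lem}

\begin{proof}
In the Wald problem, $h=\lambda+2\bar c$ is constant. Integrate (\ref{eq:W})
with $W'(0)=0$. There is exactly one $\bar m$ with $W'(\bar m)=-N/2$, given by
\begin{equation}\label{eq:fit}
4\int_0^b\gamma\cosh^2z\,dz=N .
\end{equation}
Choose the additive constant so that $W(\bar m)=N(1-\bar m)/2$.

In the bandit problem, put $k=2\sqrt\rho$. In terms of $h=1-2\rho W$, we need
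\begin{equation}\label{eq:h}
h''(m)=k^2\,\frac{h+\sqrt{h^2-m^2}}{(1-m^2)^2},\qquad h'(0)=0,
\end{equation}
with $h(\bar m)=\bar m$ and $h'(\bar m)=1$. Start from $h(0)=h_0>0$ and follow
the solution until $h=m$ or $h'=1$. This happens at some $m<1$, since
$h''\ge k^2h_0/(1-m^2)^2$.

The set of $h_0$ for which we end with $h'=1$ and $h>m$ contains $1$. It is
open, by continuous dependence and $h''>0$. The set for which we end with $h=m$
and $h'<1$ contains all small $h_0$, because $h'=O(h_0^2)$ for $m\le2h_0$. It is
also open. Indeed, shortly before the end, $h-m$ is arbitrarily small while
$h'-1$ is negative and bounded away from zero. This persists for nearby $h_0$,
and $h''$ is locally bounded.

Since $(0,\infty)$ is connected, some $h_0$ belongs to neither set, and it gives
the required solution. Extend $h$ evenly, and by $|m|$ beyond $\bar m$. In both
problems, the last claim follows from strict concavity on $(-\bar m,\bar m)$.
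\end{proof}

\begin{lem}\label{lem:shape}
In the bandit problem, regard $u=m/\gamma$ and $\gamma$ as functions of
$z\in[0,b]$, and let $k=2\sqrt\rho$. Then $u\in C^1[0,b]$, $u(b)=1$ and
$u'(b)=k$. Moreover: (a) $u'\ge k$; (b) $\gamma$ is non-increasing; (c) if
$\gamma(0)>1$, then $u'\le2$.
\end{lem}

\begin{proof}
Primes denote derivatives in $z$. Set
\[
I=\gamma\cosh z=\frac{\sinh z}{u},\qquad
H=h\cosh z=\frac{1+u^2}{2u}\sinh z .
\]
Then (\ref{eq:h}) becomes $H''-H=k^2I$.

On $(0,\bar m)$ we have $dh/dm\le1<h/m$. So $h/m=(1+u^2)/(2u)$ has a negative
derivative, and $u'>0$. Also $u'(0)=1/\gamma(0)>0$. The function
$\Psi=H-\sinh z=(1-u)^2\sinh z/(2u)$ satisfies $\Psi(b)=\Psi'(b)=0$ and
$\Psi''(b-)=k^2\sinh b$. Hence $(1-u)/\sqrt u=\sqrt{2\Psi/\sinh z}$ is $C^1$ up
to $b$, with derivative $-k$ there. This proves the first claims.

Let $\eta=I'/I=\coth z-u'/u$, which is smooth and odd on $(-b,b)$, and let
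$q=u'^2-k^2$. Substituting for $H$ in $H''-H=k^2I$ gives
\begin{equation}\label{eq:u}
u''=\frac{2uq}{1-u^2}-2\eta u' .
\end{equation}
Differentiating $\eta$ and $(1-u^2)^2q$, and using (\ref{eq:u}), we obtain
\begin{equation}\label{eq:system}
\eta'=1-\eta^2-\frac{2q}{1-u^2},\qquad
\big((1-u^2)^2q\big)'=-4(1-u^2)^2u'^2\,\eta .
\end{equation}

(a) The function $(1-u^2)^2q$ vanishes at $b$. Suppose it has a negative minimum
at $z_0\in[0,b)$. Then $\eta(z_0)=0$, by (\ref{eq:system}) if $z_0>0$ and by
oddness if $z_0=0$. The first equation in (\ref{eq:system}) gives
$\eta'(z_0)>1$. By the second, the function strictly decreases just to the right
of $z_0$. This is a contradiction, so $q\ge0$.

(b) By (a), $\eta'\le1-\eta^2$. Since $\eta(0)=0$, we get $\eta\le\tanh z$. Thus
$\gamma'/\gamma=\eta-\tanh z\le0$.

(c) We have $u'(b)=k\le u'(0)<1$, and $\gamma\ge h\ge h(0)=\gamma(0)/2>1/2$. At
an interior maximum of $u'$, (\ref{eq:u}) and $u\coth z=1/\gamma$ give
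\[
u'^2=k^2u^2+(1-u^2)u'/\gamma\le u^2u'+2(1-u^2)u'\le2u' .\qedhere
\]
\end{proof}

In the bandit problem, $v$ is therefore Lipschitz on $\mathbb R$. It vanishes
outside $(-b,b)$ and is comparable to $b-|z|$ inside. By the Yamada--Watanabe
theorem, $dz=xv\,dt+\sqrt v\,d\tilde B$ has a pathwise unique strong solution.
In the Wald problem, $v$ is smooth and positive on $[-b,b]$. So $\bm d_\Delta$
is well defined in both cases.

\begin{lem}\label{lem:bayes}
The minimal normalized Bayes regret under $P_\Delta$ is $W(0)$, and
$\bm d_\Delta$ is the unique Bayes rule. If the prior mean of $x\in\{-1,1\}$ is
$m$ instead of $0$, the minimal Bayes regret is $W(m)$.
\end{lem}

\begin{proof}
Under any rule, $m_t$ is a martingale with $d\langle m\rangle=(1-m^2)^2v\,dt$.
Since $W'$ is Lipschitz, It\^o's formula applies to $e^{-\rho t}W(m_t)$.
Together with (\ref{eq:square}), it gives
\begin{multline*}
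\E\Big[\int_0^\tau e^{-\rho t}\ell\,dt+e^{-\rho\tau}W(m_\tau)\Big]\\
=W(m_0)+\E\int_0^\tau e^{-\rho t}\Big\{\frac\gamma4
\Big(u-\frac{\lambda m}\gamma\Big)^2+v\gamma\,\I\{|m|\ge\bar m\}\Big\}dt .
\end{multline*}
The posterior terminal regret is at least $N(1-|m_\tau|)/2\ge W(m_\tau)$. So the
Bayes regret is at least $W(m_0)$, and $\bm d_\Delta$ attains this bound.

Equality forces $u=\lambda m/\gamma$ almost everywhere before $\tau$. This
determines the rule in the bandit problem, where we may take $\tau=\infty$. In
the Wald problem, equality also forces $|m_\tau|\ge\bar m$,
$\delta=\I\{m_\tau>0\}$, and zero time spent in $\{|m|\ge\bar m\}$ before
$\tau$. As $z$ is a non-degenerate diffusion, $\tau$ must be its first exit time
from $(-b,b)$.
\end{proof}

\subsection{Nature's response to $\bm d_\Delta$}

Let $\E_x$ denote expectation under $\bm d_\Delta$ when the normalized effect is
$x$, and let $R(x)$ be the normalized regret. By symmetry it suffices to
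consider $x\ge0$.

\begin{lem}\label{lem:factor}
For $x\ge0$, $R(x)=W(0)+(x-1)D(x)$, with $D$ as in (\ref{eq:D}). Also,
\begin{equation}\label{eq:infty}
\lambda\int_0^b\frac{dz}{\pi}-W(0)=\int_0^b\frac{\lambda-\gamma}{2p\pi}\,dz .
\end{equation}
\end{lem}

\begin{proof}
Let $L=W+(1-m)\,dW/dm$, regarded as a function of $z$. By (\ref{eq:W}),
\[
L(0)=W(0),\qquad L(b)=0,\qquad L(-b)=N,\qquad L'=-\gamma/p .
\]
A further differentiation gives $L'+L''/2=-\gamma-(1-m)\,d\gamma/dm$.

Along the rule, (\ref{eq:square}) gives $\rho W=\ell-v\gamma$. Since $u$
minimizes the right side, $\rho\,dW/dm=-\lambda u/2-v\,d\gamma/dm$. Combining
these identities,
\[
\rho L=\bar c+\lambda(1-\pi)+v(L'+L''/2)\quad\text{on }(-b,b).
\]
The generator of $z$ is $v(x\partial_z+\partial_z^2/2)$. It\^o's formula
therefore yields
\[
W(0)=\E_x\Big[\int_0^\tau e^{-\rho t}\Big\{\bar c+\lambda(1-\pi)
+(x-1)\frac{v\gamma}p\Big\}dt+Ne^{-\rho\tau}\I\{z_\tau=-b\}\Big].
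\]
By definition,
\[
R(x)=\E_x\Big[\int_0^\tau e^{-\rho t}\{\bar c+x\lambda(1-\pi)\}\,dt
+xNe^{-\rho\tau}\I\{z_\tau=-b\}\Big].
\]
Since $u\gamma=\lambda m$, we have $\lambda p-\pi\gamma=(\lambda-\gamma)/2$, and
so
\[
\lambda(1-\pi)-\frac{v\gamma}p=\frac{1-\pi}{2p}(\lambda-\gamma).
\]
Subtracting $W(0)$ from $R(x)$ proves the first claim. Dividing the last display
by $v$ and integrating over $(0,b)$ proves (\ref{eq:infty}), because
$W(0)=\int_0^b(\gamma/p)\,dz$.
\end{proof}

We next express $D$ through a Green's function. Let $G_x\in C^1[0,b]$ solve
\[
G_x''=(x^2+2\rho/v)\,G_x,\qquad G_x(b)=0,\qquad G_x'(b)=-1 .
\]
It is obtained by iterating
$G(z)=b-z+\int_z^b(y-z)(x^2+2\rho/v(y))G(y)\,dy$. The iteration converges
because $(b-y)/v(y)$ is bounded. The solution is positive on $[0,b)$ and
continuous in $x$. We use two of its properties:
\begin{enumerate}
\item[(G1)] The ratio $r_x=G_x/G_1$ extends continuously with $r_x(b)=1$. It is
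strictly decreasing if $x>1$, and strictly increasing if $0\le x<1$.
\item[(G2)] If a constant $a$ satisfies $a^2\le x^2+2\rho/v$ on $(0,b)$, then
$G_x'+aG_x<0$.
\end{enumerate}
For (G1), the Wronskian $G_x'G_1-G_xG_1'$ vanishes at $b$ and has derivative
$(x^2-1)G_xG_1$. For (G2), the function $e^{-az}(G_x'+aG_x)$ is non-decreasing
and is negative at $b$.

On the clock $\int v\,dt$, the process $z$ is a Brownian motion with drift $x$,
and discounting is killing at rate $\rho/v$. The standard formulas for a killed
diffusion give, with $C_x=1/|G_x'(0)|$,
\begin{equation}\label{eq:green}
\begin{split}
\E_x\int_0^\tau e^{-\rho t}f(z_t)\,dt
&=C_x\int_{-b}^b f(z)\,e^{xz}\,\frac{G_x(|z|)}{v(z)}\,dz,\\
\E_x\big[e^{-\rho\tau}\I\{z_\tau=\pm b\}\big]&=C_xe^{\pm xb}/2 .
\end{split}
\end{equation}
Let $S$ be the signed measure on $[0,b]$ with density
$(\lambda-\gamma)G_1\cosh z/v$ and an atom $Ne^{-b}/2$ at $b$. Insert
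(\ref{eq:green}) in (\ref{eq:D}), use $1/(2p)=e^{-z}\cosh z$, and add the
contributions of $z$ and $-z$. This gives
\begin{equation}\label{eq:DS}
D(x)=C_x\int w_x\,dS,\qquad
w_x=\big\{(1-\pi)e^{(x-1)z}+\pi e^{-(x-1)z}\big\}\,r_x ,
\end{equation}
where $\pi$ is read as $1$ at the atom. In particular, $D$ is continuous and
$D(1)=C_1S([0,b])$.

\begin{lem}\label{lem:key}
Suppose $D(1)=0$. Then $R(x)<R(1)$ for every $x\ge0$ with $x\ne1$. Moreover,
$\lambda\int_0^b dz/\pi\le W(0)$.
\end{lem}

\begin{proof}
The measure $S$ has total mass zero. We must show that $\int w_x\,dS$ has the
strict sign of $1-x$.

\emph{Step 1 (The Wald problem).} Here $\gamma>\lambda$, so the density of $S$
is negative. If $x>1$, (G1) gives $w_x(z)>e^{-(x-1)b}=w_x(b)$ for $z<b$. If
$x<1$, the inequality is reversed. Since
$\int w_x\,dS=\int(w_x-w_x(b))\,dS$, the first claim follows. The second follows
from (\ref{eq:infty}).

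\emph{Step 2 (The bandit problem with $x\le3$).} Write $dS=(1-\gamma)\,dM$,
where $M$ has density $G_1\cosh z/v$ and an atom $\cosh b/(2\rho)$ at $b$. This
uses $\gamma(b)=\tanh b$. By Lemma \ref{lem:shape}(b), $1-\gamma$ is
non-decreasing. It is positive at $b$ and integrates to zero. Hence
$\gamma(0)>1$, and $\gamma(z^*)=1$ for some $z^*\in(0,b)$. For every bounded,
strictly decreasing $f$,
\begin{equation}\label{eq:cross}
\int f\,dS=\int(f-f(z^*))(1-\gamma)\,dM<0 .
\end{equation}

The factor in braces in (\ref{eq:DS}) equals $\cosh((x-1)z)-u\sinh((x-1)z)$.
Substituting $u=\tanh z+u(1-\gamma)$ gives
\[
\int w_x\,dS=\int\frac{\cosh((x-2)z)}{\cosh z}\,r_x\,dS
-\int u(1-\gamma)^2\sinh((x-1)z)\,r_x\,dM .
\]
By (G1), the first integrand is strictly decreasing if $1<x\le3$, and strictly
increasing if $0\le x<1$. By (\ref{eq:cross}), the first term has the sign of
$1-x$. So does the second term, including its minus sign.

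\emph{Step 3 (A comparison of hazard rates).} We claim that every positive,
bounded, non-increasing $f$ on $[0,b)$ satisfies
\begin{equation}\label{eq:hazard}
\int_0^b(1-\gamma)\frac f\pi\,dz\le0 .
\end{equation}
Let $Q$ be the measure with density $f/\pi$. By Lemma \ref{lem:shape}(a), and
convexity of $u\mapsto\ln(2/(1+u))$,
\[
\int_z^b\frac{dy}{\pi(y)}\le\frac2k\ln\frac2{1+u(z)}
\le\frac{2\ln2}k\,(1-u(z)).
\]
So the hazard rate of $Q$ satisfies
\[
\frac{f(z)/\pi(z)}{Q([z,b])}\ge\frac1{\ln2}\cdot\frac{k}{1-u^2}.
\]
For $M$, we integrate $2\rho G_1/v=G_1''-G_1$ against $\cosh z$ and add the
atom. This gives $2\rho\,M([z,b])=G_1\sinh z-G_1'\cosh z$. Since
$2\rho/v=2k^2/(1-u^2)\ge2k^2$, (G2) gives $-G_1'\ge\sqrt2\,kG_1$. So the hazard
rate of $M$ on $[0,b)$ satisfies
\[
\frac{G_1\cosh z/v}{M([z,b])}\le\frac{2k^2}{1-u^2}\cdot\frac{G_1}{-G_1'}
\le\sqrt2\cdot\frac{k}{1-u^2}.
\]
As $\sqrt2<1/\ln2$, the normalized measure $Q$ is stochastically smaller than
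the normalized measure $M$. The function $1-\gamma$ is non-decreasing and has
mean zero under $M$. This proves (\ref{eq:hazard}). Taking $f=1/(2p)$ and using
(\ref{eq:infty}) proves the second claim of the lemma.

\emph{Step 4 (The bandit problem with $x>3$).} Separating the two terms of
$w_x$,
\[
\int w_x\,dS=\int_0^b(1-\gamma)\frac{e^{xz}G_x}{2p\pi}\,dz
+\int\pi e^{-(x-1)z}r_x\,dS .
\]
By (G2) with $a=x$, the function $e^{xz}G_x/(2p)$ is decreasing. So the first
term is at most zero, by (\ref{eq:hazard}). Since $\gamma(0)>1$, Lemma
\ref{lem:shape}(c) gives $\pi'/\pi=u'/(1+u)\le2<x-1$. The second integrand is
therefore strictly decreasing, and the second term is negative by
(\ref{eq:cross}).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\subsubsection*{Step 1 (Continuity in $\Delta$)}

We show that $U(\Delta)$ and $D(1)$ are continuous in $\Delta$. In the Wald
problem, this follows from (\ref{eq:fit}), (\ref{eq:DS}) and $G_1=\sinh(b-z)$.

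In the bandit problem, Lemma \ref{lem:bayes} gives
\[
h(m)=\sup_\pi\E\Big[\int_0^\infty\rho e^{-\rho t}m_tu_t\,dt\ \Big|\ m_0=m\Big].
\]
Changing $\rho$ to $\rho'$ changes this by at most
$\int_0^\infty|\rho e^{-\rho t}-\rho'e^{-\rho't}|\,dt$. So $h$, $\gamma$ and $v$
are continuous in $\rho$ in the supremum norm. The equation for $z$ has bounded
continuous coefficients and a unique solution in law. Hence the law of $z$ is
weakly continuous in $\rho$. Finally, (\ref{eq:green}) and (\ref{eq:DS}) give
$2D(1)=\E_1\int_0^\infty e^{-\rho t}(1-\gamma(z_t))\,dt$.

\subsubsection*{Step 2 (Some $\Delta$ has $D(1)=0$)}

The function $U$ is positive, and $U(\Delta)\le\Delta/2$. Also $U(\Delta)\to0$ as
$\Delta\to\infty$. To see this, allocate equally for $\Delta^{-3/2}$ units of
original time and then commit. The regret is
$O(\Delta^{-1/2})+\Delta\Phi(-\Delta^{1/4}/2)$ at most, where $\Phi$ is the
standard normal distribution function.

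Using $\bm d_\Delta$ against $P_{\Delta'}$ shows that
\begin{equation}\label{eq:envelope}
U(\Delta')\le R(\Delta'/\Delta)/\Delta ,
\end{equation}
with equality at $\Delta'=\Delta$. Suppose $D(1)>0$ for every $\Delta$. By Lemma
\ref{lem:factor}, $U(\Delta')<U(\Delta)$ whenever $\Delta'$ is slightly below
$\Delta$. The continuous function $U$ then attains its minimum over any compact
interval only at the left endpoint. So $U$ is increasing, which contradicts its
limit at infinity. Similarly, $D(1)<0$ for every $\Delta$ would make $U$
decreasing, which contradicts its limit at zero. By Step 1, $D(1)=0$ at some
$\Delta^*$.

\subsubsection*{Step 3 (Parts (i) and (ii))}

By Lemma \ref{lem:key}, the regret of $\bm d_{\Delta^*}$ is maximized exactly at
$\theta=\pm\Delta^*$, where it equals $U(\Delta^*)$. By (\ref{eq:envelope}),
$\Delta^*$ is the unique maximizer of $U$. It is therefore also the only
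$\Delta$ with $D(1)=0$. By Lemma \ref{lem:bayes}, every other rule has Bayes
regret strictly above $V^*$ under $P_{\Delta^*}$. This proves (i) and (ii).

\subsubsection*{Step 4 (Part (iii))}

Normalize with $\Delta=\Delta^*$, and fix $\kappa>0$. Before the experiment, let
nature draw $x=\pm1$ with equal probabilities. Independently, let it draw
$\nu_0\sim\mathcal N(0,\kappa)$ and let $\nu_t-\nu_0$ be $\kappa$ times a Wiener
process. This is a prior over non-random continuous time effects.

Given $x$, the process $X-x\int u\,dt/2$ is an observation of $\nu$ in white
noise. The Kalman--Bucy filter has constant variance $\kappa$, and its mean
solves
\[
d\hat\nu^x=\kappa\{dX-(\hat\nu^x+xu/2)\,dt\},\qquad\hat\nu^x_0=0 .
\]
Hence $\hat\nu^x=\hat\nu^0-x\bar u/2$, where $d\bar u=\kappa(u-\bar u)\,dt$ and
$\bar u_0=0$. Note that $|\bar u|\le1$. In the DM's filtration, the drift of $X$
given $x$ is $\hat\nu^0+x(u-\bar u)/2$. The posterior mean $m_t$ of $x$ is
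therefore a martingale with $d\langle m\rangle=(1-m^2)^2\iota\,dt$, where
\[
\iota=v+\frac{(u-\bar u)^2}4=\frac{1-\bar u^2}4-\frac{\bar u(u-\bar u)}2 .
\]

Fix $K=[-m_1,m_1]$ with $\bar m<m_1<1$. Consider any rule with finite Bayes
regret $\mathcal R$. Since $\ell$ is bounded away from zero for $m\in K$,
\begin{equation}\label{eq:K}
\E\int_0^\tau e^{-\rho t}\I_K(m_t)\,dt\le C\mathcal R
\end{equation}
for a constant $C$. Given $\alpha>0$, choose a smooth $g$ supported in $K$ with
$\gamma\,\I\{|m|<\bar m\}\le g\le\gamma+\alpha\I_K$. By (\ref{eq:square}) applied
at $\bar u$,
\[
\ell(m,u)-g\iota-\rho W\ge-\alpha\I_K+(u-\bar u)\,\partial_{\bar u}F,\qquad
F(m,\bar u)=\frac{g(m)\bar u^2}4-\frac{\lambda m\bar u}2 .
\]
The function $F$ is bounded, $\partial_m^2F$ is bounded and supported in $K$,
and $0\le\iota\le1$. Apply It\^o's formula to $e^{-\rho t}(W-F/\kappa)$ up to
$\tau\wedge T$. The terms in $(u-\bar u)\,\partial_{\bar u}F$ cancel. Letting
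$T\to\infty$ and using (\ref{eq:K}),
\[
\mathcal R\ge W(0)-\alpha C\mathcal R-C_\alpha(1+\mathcal R)/\kappa ,
\]
where $C_\alpha$ depends on neither the rule nor $\kappa$. Let $\kappa\to\infty$
and then $\alpha\to0$. The minimax regret over non-random continuous time
effects is thus at least $V^*$. Part (i) gives the reverse inequality. \qed

\subsection{Proof of Corollaries \ref{cor:wald} and \ref{cor:bandit}}

Let $a_\pm=(h\pm\lambda m)/2$. Then $\gamma=(\sqrt{a_+}+\sqrt{a_-})^2$ and
$\lambda m=a_+-a_-$. So (\ref{eq:rule}) gives $\pi/(1-\pi)=\sqrt{a_+/a_-}$. Both
sampling formulas follow, since $a_+=\bar c+\lambda p-\rho W$ and
$a_-=\bar c+\lambda(1-p)-\rho W$.

In the Wald problem with $c=0$, we have $\gamma=\lambda(1+\sech z)$ and
$1/v=2(1+\cosh z)$. Equation (\ref{eq:fit}) gives
$N=\lambda(\sinh2b+2b+4\sinh b)$. With $G_1=\sinh(b-z)$, the condition
$S([0,b])=0$ becomes
\[
\lambda(b\sinh b+2\cosh b-2)=Ne^{-b}/2 ,
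\]
which is (\ref{eq:b}). Its positive root is unique because $\Delta^*$ is.
Integrating (\ref{eq:W}) gives
\[
W(0)=\frac{N}{1+e^{2b}}+\lambda(b\tanh b+2-2\sech b).
\]
The two summands are equal at the root, which gives the formula for $V^*$.

In the bandit problem, monotonicity follows from Lemma \ref{lem:shape}. The
comparison with $p$ follows from $\pi-p=u(1-\gamma)/2$ and Step 2 of Lemma
\ref{lem:key}. Finally, apply (\ref{eq:green}) to the same diffusion with no
discounting and $f=1$. Since $v$ is comparable to $b-|z|$, this gives
$\E_x\tau<\infty$. \qed

\subsection{Proof of Theorem \ref{thm:discrete}}

Normalize with $\Delta=\Delta^*$ and let $\epsilon=\Delta^*/\sqrt n$. A period
has length $\epsilon^2$, and the discount factor is $1-\rho\epsilon^2$. Write
$\zeta_j=\epsilon(A_j-\pi_j)\xi_j$.

\subsubsection*{Step 1 (Lower bound)}

Take any rule, and let $\pi_j$ be its assignment probability given the history.
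Let $x=\pm1$ with equal probabilities. Let outcomes be binary, with
$\xi_j=2Y_j-1$ and
$\E[\xi_j\mid A_j,\mathcal F_{j-1},x]=x\epsilon(A_j-\pi_j)$. For large $n$ these
are two environments in $\mathcal E$, with $\theta=\pm\Delta^*$.

The likelihood of $\xi_j$ is $(1+x\zeta_j)/2$. So the posterior mean of $x$ moves
from $m$ to $m'=(m+\zeta_j)/(1+m\zeta_j)$. Conditionally on the past,
\[
\E[m'-m]=0,\qquad |m'-m|\le\frac{\epsilon}{1-\epsilon},\qquad
\E(m'-m)^2\le\frac{(1-m^2)^2v_j\epsilon^2}{1-\epsilon}.
\]
Take $K$ as in (\ref{eq:K}). By (\ref{eq:W}), Taylor's theorem and continuity of
$\gamma$,
\[
\E W(m')\ge W(m)-\{\gamma(m)+o(1)\I_K(m)\}\,v_j\epsilon^2 ,
\]
uniformly in $m$ and $\pi_j$. Then (\ref{eq:square}) gives
\[
\ell\epsilon^2+(1-\rho\epsilon^2)\,\E W(m')\ge W(m)-o(1)\I_K(m)\,\epsilon^2 .
\]
Sum over periods with discounting, and use the discrete form of (\ref{eq:K}).
The Bayes regret $\mathcal R$ satisfies $\mathcal R\ge W(0)-o(1)\mathcal R$,
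uniformly over rules.

\subsubsection*{Step 2 (Upper bound for bounded $x$)}

Under $\bm d_n$, the increments of $z=\Delta^*Z$ are the $\zeta_j$. In every
environment,
\begin{equation}\label{eq:moments}
\E[\zeta_j\mid\mathcal F_{j-1}]=xv_j\epsilon^2,\qquad
\E[\zeta_j^2\mid\mathcal F_{j-1}]=v_j\epsilon^2,\qquad
|\zeta_j|\le\epsilon,\qquad|x|\epsilon\le2 .
\end{equation}
By symmetry and passing to subsequences, it suffices to bound the regret along
a sequence of environments with $0\le x_n\to x\in[0,\infty]$.

In the Wald problem, (\ref{eq:moments}) shows that $(z+b+1)^2$ has conditional
drift at least $v_j\epsilon^2$ before stopping. As $v$ is bounded below, the
expected remaining duration is bounded uniformly over histories and $n$. The
durations therefore have bounded second moments. In both problems, the regret
remaining after any history is $O(1+x_n)$.

Suppose $x<\infty$. In the Wald problem, extend $\pi$ by constants beyond
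$\pm b$. We use the diffusion approximation theorem of Ethier and Kurtz (1986,
Theorem 7.4.1). It gives weak convergence when the jumps vanish, the cumulative
conditional means and variances asymptotically match continuous drift and
variance coefficients, and the limit equation has a unique solution in law. By
(\ref{eq:moments}), $z$ converges weakly to the solution of
$dz=xv\,dt+\sqrt v\,d\tilde B$.

In the bandit problem, regret is a bounded continuous functional of the path, up
to $o(1)$. In the Wald problem, the exit time and exit side are almost surely
continuous functionals of the limit path, and the durations are uniformly
integrable. In both cases the regret converges to $R(x)\le W(0)$.

\subsubsection*{Step 3 (Upper bound for $x_n\to\infty$)}

Let $J'$ be the first exit time of $z$ from $(-b/2,b)$. Since
$|x_n\zeta_j/2|\le1$, and $e^y\le1+y+y^2$ for $|y|\le1$, (\ref{eq:moments}) makes
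$e^{-x_nz_j/2}$ a supermartingale. The probability of exiting below is thus at
most $e^{-x_nb/4}$. So the regret incurred after $J'$ is
$O(x_ne^{-x_nb/4})=o(1)$.

Optional stopping gives $\E\sum_{j\le J'}v_j\epsilon^2\le(b+\epsilon)/x_n\to0$.
In particular, the sampling costs in the Wald problem vanish. Let $f$ be a $C^2$
function with bounded second derivative that equals $\lambda\int_z^b dy/\pi(y)$
on $[-b/2,b]$. For $j\le J'$, (\ref{eq:moments}) gives
\[
\E[f(z_j)-f(z_{j-1})\mid\mathcal F_{j-1}]
=-\lambda x_n(1-\pi_j)\epsilon^2+O(v_j\epsilon^2).
\]
Also $f(z_j)\ge-O(\epsilon)$ for $j\le J'$. Summing, the in-sample regret up to
$J'$ is at most $f(0)+o(1)$. By the last claim of Lemma \ref{lem:key},
$f(0)\le W(0)$.

Steps 2 and 3 show that the maximum normalized regret of $\bm d_n$ is at most
$W(0)+o(1)$. Together with Step 1, this proves the theorem. \qed

\end{document}
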